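\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{a4wide}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\Lev}{\mathcal L}

\title{\it The Stein property of algebraic varieties is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
{\it Abstract}.\,- We prove that no algorithm decides whether a smooth quasi-affine variety, given by equations over $\Q$, is a Stein manifold. In fact, every recursively enumerable set of integers is the locus of non-Stein fibres in a smooth algebraic family over the affine line. The proof constructs plurisubharmonic exhaustions on fibre products of modifications of Serre's surface.

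\tableofcontents

\section{Introduction}

\subsection{The viewpoint of function theory: Stein versus affine}

Let $X$ be a smooth algebraic variety over a subfield of $\C$. We call $X$ {\it Stein} if the complex manifold $X(\C)$ is Stein. A quasi-affine variety over $\Q$ is specified by two finite lists of polynomials with rational coefficients: it is the set where all members of the first list vanish and some member of the second does not. It is an old problem to characterize Stein varieties in algebraic terms. We study its effective form.

\medskip\noindent
{\bf Question 1}: {\it is there an algorithm which, given the equations of a smooth quasi-affine variety $X/\Q$, decides whether $X$ is Stein?}

\medskip
We have not seen the question stated in this form, but the underlying problem has been approached from several sides.

\smallskip
i) Affine varieties are Stein, and the converse holds for curves. Serre noticed that it fails for surfaces: the universal vectorial extension of an elliptic curve is biholomorphic to $\C^*\times\C^*$, while its regular functions are constant. Hartshorne \cite[Ch.~VI, \S 3]{Ha} presents this example, and raises the problem of recognizing the curves on a projective surface whose complement is Stein.

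ii) To a smooth compact curve of self-intersection zero, Ueda \cite{Ue} attaches a sequence of obstruction classes, each determined by a finite infinitesimal neighbourhood. If one of them is non-zero, the curve has strongly pseudoconcave neighbourhoods. This accounts for Serre's example by a finite computation.

iii) Neeman \cite{Ne} found quasi-affine varieties which are Stein but not affine. Hartogs' theorem provides a necessary condition of an algebraic nature: a morphism from a normal variety to a Stein variety extends across closed subsets of codimension at least $2$. Conditions of this kind are studied by Brenner \cite{Br}. They are not sufficient, see Grauert \cite{G2} and Col\c{t}oiu and Diederich \cite{CD}.

iv) Inaba, Iwasaki and Saito \cite{IIS} show that the Riemann--Hilbert correspondence maps each of Okamoto's surfaces for the sixth Painlev\'e equation \cite{Ok} properly onto an affine cubic surface. It is an isomorphism when the parameters avoid the walls of an affine Weyl group. So the Stein property can depend on the integrality of a parameter.

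\medskip
These results leave open the existence of a general criterion which could be checked on the equations. We show that there is none.

\medskip\noindent
{\bf Main Theorem}. {\it Let $\mathcal R\subset\Z$ be a recursively enumerable set. There exist a quasi-affine variety $X/\Q$ and a smooth surjective morphism $X\to\A^1$, with irreducible fibres $X_a$ $(a\in\C)$, having the following properties.

\smallskip\noindent
{\bf (A)} $X_a$ is Stein if and only if $a\notin\mathcal R$.

\smallskip\noindent
{\bf (B)} For every $a\in\C$,

i) $X_a$ is not affine;

ii) if $Y$ is a normal complex variety and $S\subset Y$ is closed of codimension at least $2$, every morphism $Y\setminus S\to X_a$ extends to $Y$.}

\medskip
For instance, there is an algebraic family whose fibre over $a\in\C$ is Stein exactly when $a$ is not a prime number. Being quasi-affine, the fibres contain no compact curves. By Part (B), neither affineness nor the Hartogs condition separates the Stein fibres from the others.

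\subsection{The viewpoint of logic: Hilbert's tenth problem}

By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat}, for each recursively enumerable $\mathcal R\subset\Z$ there is a polynomial $P\in\Z[a,x_1,\dots,x_r]$ such that
\begin{equation}\label{dprm}
\mathcal R=\{a\in\Z:\ P(a,x)=0 \text{ for some } x\in\Z^r\}.
\end{equation}
The equations of $X$ will be obtained mechanically from $P$, and its fibres will have dimension $2r+7$. Now, Sun \cite{Su} proved that no algorithm decides the solvability in integers of polynomial equations in $11$ unknowns. Taking such an equation for $P$, setting $a=0$, and multiplying $X_0$ by an affine space, we get a negative answer to Question~1.

\begin{Corollary}
Let $d\ge 29$. No algorithm decides whether a smooth, geometrically irreducible, quasi-affine variety of dimension $d$ over $\Q$ is Stein. The Stein ones do not even form a recursively enumerable set.
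\end{Corollary}

Indeed, a list of the Stein varieties would provide a list of the unsolvable equations, and the solvable ones can be listed by trial. Thus no system of finite, mechanically verifiable certificates accounts for all Stein varieties.

The Riemann hypothesis and the consistency of ZFC are each equivalent to the unsolvability of a specific diophantine equation \cite{DMR}. Hence:

\begin{Corollary}
One can write down a smooth quasi-affine variety over $\Q$ which is Stein if and only if the Riemann hypothesis holds, and another which is Stein if and only if {\rm ZFC} is consistent.
\end{Corollary}

Other undecidable problems in algebraic geometry are surveyed in \cite{Po}. The device of encoding an equation by the integrality of residues is familiar from linear differential equations with parameters, see \cite{Bo}. Our method does not reach the following points.

\medskip\noindent
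{\bf Question 2}: {\it is the Stein property decidable for surfaces, or for threefolds? Do the non-Stein varieties form a recursively enumerable set?}

\subsection{Plan of the paper}

\noindent
$\bullet$ In \S 2, we modify one fibre of Serre's surface. This gives a family of surfaces $N_\theta$, $\theta\in\C^*$, over a fixed elliptic curve $E$. The Main Theorem is reduced to three statements on their fibre products over $E$.

\smallskip\noindent
$\bullet$ Section 3 lists the ingredients of the proof, and settles the non-Stein half of Part (A). The algebraic ingredient, proved in \S 4, is

\smallskip
\centerline{\bf $N_\theta$ contains a compact curve $\Leftrightarrow$ $\theta$ is an integer.}

\smallskip\noindent
$\bullet$ The substantial half of Part (A) is treated in \S 5. For a family of fibre products over an affine base, we show that

\smallskip
\centerline{\bf no fibre contains a compact curve $\Rightarrow$ the total space is Stein.}

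\smallskip\noindent
This rests on a Main Lemma about plurisubharmonic functions, proved in \S 6.

\smallskip\noindent
$\bullet$ The Appendix contains the proof of Part (B).

\section{Reformulation of the Main Theorem}

\subsection{Introducing the surfaces $N_\theta$}

Let $E/\Q$ be the elliptic curve $\wp'^2=4\wp^3-4\wp+1$, of conductor $37$, with origin $0$. Its rational point $Q=(0,1)$ has infinite order. We write $E(\C)=\C/\Lambda$, with coordinate $z$. The odd rational function
$$t=-2\wp/\wp'=z+O(z^3)$$
is regular on the affine neighbourhood $U=E\setminus\{\wp\wp'=0\}$ of $0$, and has no other zero there. Let $T=\G_m$, with coordinate $\theta$, and set
$$N'=(E\setminus\{0\})\times T\times\A^1_u,\qquad
N''=\{(z,\theta,v,g)\in U\times T\times\A^2:\ v^2-\theta^2=t^2g\}.$$
We glue these varieties over $U\setminus\{0\}$ by the rule
$$v=1+tu .$$
The result is a variety $N/\Q$ with an affine morphism to $E\times T$. This morphism is smooth, because $v=\pm\theta\ne0$ above $z=0$. We denote by $N_\theta$ the surface lying over $\theta\in\C^*$. Its fibre over a non-zero point of $E$ is an affine line, and its fibre over $0$ consists of two affine lines. It carries the involution
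$$\iota:(z,u)\mapsto(-z,-u),$$
which leaves $v$ and $g$ invariant. (Serre's surface is obtained by gluing in the single line with coordinate $u+1/t$ instead.)

\subsection{Fibre products and reformulation}

Let $Z$ be a smooth irreducible affine variety over $\C$, and let $\theta_1,\dots,\theta_n$ $(n\geq1)$ be invertible regular functions on $Z$. We call $x\in Z(\C)$ {\it resonant} if all the $\theta_i(x)$ are integers. Let $W=W(Z)$ be the fibre product over $E\times Z$ of the pull-backs of $N$ under the maps $\theta_i:Z\to T$. Its fibre over $x$ is
$$W_x=N_{\theta_1(x)}\times_E\dots\times_E N_{\theta_n(x)} .$$
The morphism $W\to E\times Z$ is smooth, surjective and affine. Since its generic fibre is irreducible, so is $W$.

Consider the line bundles $L=\mathcal O_E((0))$, of degree $1$, and $M=\mathcal O_E((Q)-(0))$, of degree $0$ and of infinite order. Writing $L^\times, M^\times$ for the complements of their zero sections, we set
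$$X(Z)=W\times_E M^\times\times_E L^\times .$$
This is a smooth irreducible variety. It is quasi-affine, since $L^\times$ is quasi-affine and the projection $X(Z)\to L^\times$ is an affine morphism.

\begin{Theorem}
If $Z$ has no resonant point, then $X(Z)$ is Stein.
\end{Theorem}

\begin{Theorem}
If $Z$ has a resonant point, then $X(Z)$ is not holomorphically convex.
\end{Theorem}

\begin{Theorem}
In both cases, $X(Z)$ is not affine, and it has the extension property {\rm (B.ii)}.
\end{Theorem}

\noindent
{\bf Theorems 1, 2, 3 $\Rightarrow$ Main Theorem}. Take $P$ as in (\ref{dprm}), and introduce one more variable $x_0$. Let $Z$ be the principal open subset of $\A^{r+2}$, with coordinates $(a,x_0,\dots,x_r)$, on which the $n=r+3$ functions
$$x_0,\quad x_0+x_1,\ \dots,\ x_0+x_r,\quad x_0+a,\quad \frac1{1+3x_0P(a,x_1,\dots,x_r)}$$
are regular and invertible, and take these functions for the $\theta_i$. Then $X=X(Z)$ is defined over $\Q$, and is smooth over the $a$-line. For each $a\in\C$, the fibre $Z_a$ is a non-empty affine open subset of $\A^{r+1}$, and $X_a=X(Z_a)$ has dimension $(r+1)+1+n+2=2r+7$.

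At a resonant point of $Z_a$, all of $a,x_0,\dots,x_r$ are integers, $x_0\neq0$, and $1+3x_0P=\pm1$. This forces $P=0$, so $a\in\mathcal R$. Conversely, let $a\in\mathcal R$. An integral solution of $P(a,x)=0$, together with a large integer $x_0$, gives a resonant point of $Z_a$. So Theorems 1 and 2 yield Part (A), and Theorem 3 yields Part (B).

Finally, the construction is effective. Fix locally closed embeddings over $\Q$ of the three quasi-affine varieties $L^\times$, $M^\times\times_EL^\times$ and $N\times_EL^\times$ in affine spaces, such that their maps to $L^\times$ and to $T$ are coordinate projections. Equations for $X$ are then obtained by copying these fixed equations, and adding those of $Z$ and of the graphs of the $\theta_i$. \qed

\section{The line of proof}

\subsection{The algebraic ingredient}

\begin{Proposition}
Let $\theta\in\C^*$. The surface $N_\theta$ contains a compact analytic subset of positive dimension if and only if $\theta\in\Z$.
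\end{Proposition}

This is proved in \S 4. We shall use it through the following consequence.

\medskip\noindent
{\bf Corollary}. {\it If $x$ is not resonant, $W_x$ contains no compact analytic subset of positive dimension. If $x$ is resonant, $W_x$ contains an irreducible compact curve which projects onto $E$.}

\medskip\noindent
{\it Proof}: the fibres of $W_x$ and of $N_\theta$ over $E$ are affine. So an irreducible compact analytic subset of positive dimension of either one is a curve, finite and surjective over $E$. Such a curve in $W_x$ projects to a compact curve in each $N_{\theta_i(x)}$. Conversely, given compact curves $\Gamma_i\subset N_{\theta_i(x)}$, take a one-dimensional component of $\Gamma_1\times_E\dots\times_E\Gamma_n$. \qed

\medskip\noindent
{\bf Proposition 1 $\Rightarrow$ Theorem 2}. Let $\Gamma$ be the normalization of an irreducible compact curve in $W$ projecting onto $E$, and let $f$ be a holomorphic function on $X(Z)$. Pull $f$ back to $\Gamma\times_EM^\times\times_EL^\times$, and expand it in a Laurent series along the fibres $\C^*\times\C^*$. The term of bidegree $(i,j)$ is a holomorphic section over $\Gamma$ of the pull-back of $M^{-i}\otimes L^{-j}$. For $j>0$, this bundle has negative degree, and the term vanishes.

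Fix one fibre $\C^*\times\C^*$. We have shown that every holomorphic function on $X(Z)$ is bounded on its subset $\{1\}\times\{|\lambda|\geq1\}$. This subset is closed in $X(Z)$ and not compact, so $X(Z)$ is not holomorphically convex. \qed

\subsection{The analytic ingredients}

We write $\Lev(\varphi)$ for the Levi form of a smooth real function $\varphi$, and abbreviate ``plurisubharmonic'' to psh. An {\it exhaustion} is a continuous real function whose sublevel sets $\{\varphi\le c\}$ are compact. We need two classical theorems.

\medskip\noindent
{\bf (S1)} (Grauert \cite{G1}, Narasimhan \cite{Na}.) {\it Suppose that a complex manifold has a smooth exhaustion which is strictly psh outside a compact set, and has no compact analytic subset of positive dimension. Then it is Stein. Moreover, a manifold is Stein if and only if it has a smooth strictly psh exhaustion.}

\medskip\noindent
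{\bf (S2)} {\it Let $\psi$ be a smooth psh function on a complex manifold. If all the open sets $\{\psi<R\}$ are Stein, then so is the manifold.}

\medskip\noindent
In (S2), each sublevel set is Runge in the larger ones \cite{Na}, so that the exhaustion theorem of Stein \cite{St} applies.

We also use twice an elementary fact, proved by compactness of the unit sphere bundle.

\medskip\noindent
{\bf (H)} {\it Let $H_1,H_2$ be continuous hermitian forms on a vector bundle over a compact space. If $H_2\geq0$, and $H_1$ is positive definite on the kernel of $H_2$ at each point, then $H_1+CH_2$ is positive definite for all large $C$.}

\subsection{What is left to prove}

The absence of compact curves does not by itself make a variety Stein, as $M^\times$ shows. What we need is convexity at infinity, uniformly in $\theta$, with a definite gain in the direction of $E$. For a compact set $K\subset\C^*$, let $N_K$ be the part of $N(\C)$ lying over $K$. Levi forms are taken on the threefold $N(\C)$, and $|dz|^2$ denotes the pull-back of the flat metric of $E$.

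\medskip\noindent
{\bf Main Lemma}. {\it There exist a smooth function $\varphi:N(\C)\to\R$ and a constant $\delta>0$ such that, for every compact $K\subset\C^*$:

\smallskip
a) $\varphi$ is an exhaustion of $N_K$;

b) $\Lev(\varphi)$ is positive definite on the tangent lines to the fibres of $N\to E\times T$;

c) $\Lev(\varphi)-\delta|dz|^2$ is positive definite at all points of $N_K$ outside a compact set.}

\medskip
It remains to prove Proposition 1, to deduce Theorem 1 from it and the Main Lemma, and to prove the Main Lemma.

\section{A first step: the case of one surface}

We prove Proposition 1. The computations are in the style of the theory of tangential covers of Treibich and Verdier \cite{TV}.

\subsection{A compact curve forces $\theta$ to be an integer}

Let $\Gamma\subset N_\theta$ be an irreducible compact curve, of degree $m\geq1$ over $E$. Over a general point $z\in E$, let $u_1,\dots,u_m$ be the values of $u$ on $\Gamma$, and let $v_i,g_i$ be the corresponding values of $v,g$. The $u_i$ are distinct. The $g_i$ stay bounded as $z\to0$, so the sheets fall into two groups, of sizes $m_+$ and $m_-$, on which
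\begin{equation}\label{sheets}
v_i=\pm\theta+O(t^2),\qquad u_i=\frac{\pm\theta-1}{t}+O(t).
\end{equation}
Put $k=m_+-m_-$. Symmetric polynomials in the $u_i$ are elliptic functions, holomorphic outside $0$. In particular, $\sum u_i$ has at most one simple pole, so its residue vanishes:
\begin{equation}\label{trace}
\theta k=m .
\end{equation}
Hence $k\neq0$. Since $k\equiv m \pmod 2$, it suffices to show that $|k|\leq2$.

\medskip
First, $\iota\Gamma=\Gamma$. Otherwise, let $u'_j$ be the values of $u$ on $\iota\Gamma$, a curve with the same invariants $m_\pm$. Then $\prod_{i,j}(u_i-u'_j)$ is a non-zero elliptic function, holomorphic outside $0$. By (\ref{sheets}), its order at $0$ is at least $m_+^2+m_-^2-2m_+m_-=k^2>0$. This is impossible.

So $\iota$ acts on the normalization $\tilde\Gamma$, and $C=\tilde\Gamma/\iota$ has degree $m$ over the $\wp$-line $\PP^1=E/\pm1$. Denote by

\smallskip
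- $\rho_\Gamma$ the degree of the ramification divisor of $\tilde\Gamma\to E$ above $E\setminus\{0\}$;

- $\rho_C$ the degree of the ramification divisor of $C\to\PP^1$ above $\A^1$;

- $e$ the degree of the ramification divisor of $C\to\PP^1$ above $\infty$.

\smallskip\noindent
The discriminant $\Delta=\prod_{i<j}(u_i-u_j)^2$ is a non-zero elliptic function, holomorphic outside $0$, with at least $\rho_\Gamma$ zeros there. Let us bound its order at $0$. For two sheets in different groups, $u_i-u_j\sim\pm2\theta/t$. For two sheets in the same group,
$$u_i-u_j=\frac{t\,(g_i-g_j)}{v_i+v_j}.$$
Up to a unit at $0$, therefore, $\Delta$ equals $t^{k^2-m}\Delta_+\Delta_-$, where $\Delta_\pm$ is the discriminant of the $g_i$ in each group. Being $\iota$-invariant, $v$ and $g$ are holomorphic functions on $C$ near the fibre over $\infty$. Thus $\Delta_+\Delta_-$ is holomorphic in the local parameter $t^2$ of $\PP^1$, and vanishes to order at least $e$ in this parameter. Since the divisor of $\Delta$ has degree $0$,
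$$\rho_\Gamma\le m-k^2-2e .$$

Now compute the ramification of $\tilde\Gamma\to\PP^1$ above $\A^1$ in two ways. Through $E$, it is $\rho_\Gamma+3m$. Through $C$, it is at least $2\rho_C$. Hence $2\rho_C\le4m-k^2-2e$, and the Hurwitz formula for $C\to\PP^1$ gives
$$-2\le-2m+\rho_C+e\le-k^2/2 .$$
So $|k|\le2$, and $\theta\in\Z$ by (\ref{trace}).

\subsection{Each non-zero integer carries a compact curve}

As $N_\theta=N_{-\theta}$, let $\theta$ be a positive integer. For $l\geq0$, let $V_l$ be the space of polynomials
$$F=\sum_{j=0}^{2l}f_j\,u^{2l-j},$$
where $f_j$ is an elliptic function of parity $(-1)^j$, holomorphic outside $0$, with a pole of order at most $j$ at $0$. Such functions form a space of dimension $i+1$ if $j=2i$, and of dimension $i$ if $j=2i+1$. Therefore
$$\dim V_l=l^2+l+1,$$
$f_0$ is constant, and $f_1=0$. Notice that $V_l\subset V_{l+1}$. Setting $s=t^2$, we attach to $F\in V_l$ the element
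$$F_l(s,v)=t^{2l}F=\sum_j t^jf_j\,(v-1)^{2l-j}\in\C\{s\}[v].$$
Since $f_1=0$, the polynomial $F_l(0,v)$ has the form
\begin{equation}\label{shape}
f_0(v-1)^{2l}+(\text{terms of degree}\le 2l-2).
\end{equation}

We look for $F\in V_\theta$ such that $F_\theta$ has multiplicity at least $\theta+1$ at $(s,v)=(0,\theta)$, and at least $\theta-1$ at $(0,-\theta)$. These are $\binom{\theta+2}{2}+\binom{\theta}{2}=\theta^2+\theta+1$ linear conditions. Among them, $2\theta$ express that $F_\theta(0,v)$ is a scalar multiple of $(v-\theta)^{\theta+1}(v+\theta)^{\theta-1}$. The roots of this polynomial add up to $2\theta$, so it belongs to the $2\theta$-dimensional space (\ref{shape}). These $2\theta$ conditions thus have rank at most $2\theta-1$, and there is a solution $F\neq0$.

We claim that its coefficient of $u^{2\theta}$ is non-zero. Let $l\le\theta$ be minimal with $F\in V_l$. Then $F_l(0,v)\neq0$. Indeed, otherwise each even function $t^jf_j$ would vanish to order at least $2$ at $0$, and $F$ would lie in $V_{l-1}$ (or be zero, if $l=0$). From $F_\theta=s^{\theta-l}F_l$, we see that $F_l$ has multiplicities at least $l+1$ and $l-1$ at the two points. This excludes $l=0$, and gives
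$$F_l(0,v)=c\,(v-\theta)^{l+1}(v+\theta)^{l-1},\qquad c\neq0 .$$
The roots add up to $2\theta$, and also to $2l$ by (\ref{shape}). So $l=\theta$ and $f_0=c\neq0$, as claimed.

The curve $F=0$ is therefore finite over $E\setminus\{0\}$. At each of the points $(0,\pm\theta)$, the multiplicity of $F_\theta$ equals the vanishing order of $F_\theta(0,v)$. By the Weierstrass preparation theorem, all roots of $F_\theta(s,\cdot)$ then satisfy $v=\pm\theta+O(s)$. So $v$ and $g=(v^2-\theta^2)/s$ remain bounded on the curve as $z\to0$, and its closure in $N_\theta$ is compact. This proves Proposition 1. \qed

\medskip\noindent
{\bf Remark 1}. i) For $\theta=1$, the curve is $u=0$. For $\theta=2$, it is parametrized by $z=2y$, $u=\wp''(y)/(2\wp'(y))$, with $y\in E$.

ii) After resolution of its three double points, $N_\theta/\iota$ is one of Okamoto's surfaces, written in the elliptic coordinates of \cite{Man}. Proposition 1 is thus a form of the known description of their Riccati curves \cite{Sa}, \cite{ST}, and we claim no novelty for it. We have proved it directly so as not to rely on this identification. Another threefold with countably many compact curves is studied in \cite{LO}.

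\section{The general case}

We deduce Theorem 1 from Proposition 1 and the Main Lemma. A $\C^*$-bundle over a Stein manifold is Stein, since it is a closed submanifold of the sum of the associated line bundle and its dual. So it suffices to show that $W$ is Stein.

Let $\psi$ be a smooth strictly psh exhaustion of $Z(\C)$, viewed also as a psh function on $W$. Fix $R\in\R$, and put
$$Z_R=\{x\in Z(\C):\psi(x)\le R\},\qquad W_R=\bigcup_{x\in Z_R}W_x .$$
By (S2), it is enough to prove that the open set $\{\psi<R\}$ of $W$ is Stein.

\subsection{Convexity at infinity of the fibre product}

A point of $W_R$ can tend to infinity while all but one of its $n$ components stay in the region where $\varphi$ is not psh. The gain $\delta|dz|^2$ on the remaining component will be amplified to make up for all the others.

\begin{Lemma}
There is a smooth function $\Phi$ on $W$ which is an exhaustion of $W_R$, and is strictly psh at all points of $W_R$ outside a compact set.
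\end{Lemma}

\noindent
{\it Proof}: let $K\subset\C^*$ be a compact set containing all the $\theta_i(Z_R)$. Choose $c_0$ such that (c) holds on $N_K\cap\{\varphi>c_0\}$. By (a), (b) and (H), there is $C>0$ such that
$$\Lev(\varphi)+C(|dz|^2+|d\theta|^2)>0\quad\text{on }N_K\cap\{\varphi\le c_0\}.$$
Take a smooth convex function $\chi:\R\to\R$ with $\chi(y)=y$ for $y\le c_0$, and $\chi'(y)\geq nC/\delta$ for $y\geq c_0+1$. Take $A>0$ such that $A\Lev(\psi)-C\sum_i|d\theta_i|^2$ is positive definite along $Z_R$. Writing $\nu_i:W\to N$ for the $n$ projections, set
$$\Phi=A\psi+\sum_{i=1}^n\chi\circ\varphi\circ\nu_i .$$
By (a), this is an exhaustion of $W_R$.

Let $\xi$ be a tangent vector to $W$ at a point of $W_R$, and put $\xi_i=d\nu_i(\xi)$. Since $\Lev(\chi\circ\varphi)\geq\chi'(\varphi)\Lev(\varphi)$, the $i$-th term of the sum contributes to $\Lev(\Phi)(\xi)$ at least
$$\begin{cases}
-C\,|dz(\xi)|^2-C\,|d\theta_i(\xi)|^2 & \text{if } \varphi\circ\nu_i\le c_0,\\
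0 & \text{if } \varphi\circ\nu_i> c_0,\\
nC\,|dz(\xi)|^2 & \text{if } \varphi\circ\nu_i\geq c_0+1,
\end{cases}$$
with strict inequality when $\xi_i\neq0$. Outside a compact subset of $W_R$, the last case occurs for at least one index. There,
$$\Lev(\Phi)(\xi)\ \geq\ A\Lev(\psi)(\xi)-C\sum_i|d\theta_i(\xi)|^2\ \geq\ 0 .$$
The first inequality is strict if some $\xi_i$ is non-zero. The second is strict if $\xi$ has non-zero image in the tangent space of $Z$. For $\xi\neq0$, one of these holds. \qed

\subsection{Proof of Theorem 1}

Assume that $Z$ has no resonant point. The following argument belongs to the theory of $1$-convex maps of Knorr and Schneider \cite{KS}. For a submersion it is short, and we give it in full.

Choose $c$ such that $\Phi$ is strictly psh at the points of $W_R\cap\{\Phi\geq c\}$, and let $B$ be the compact set $W_R\cap\{\Phi\le c+1\}$. For $x\in Z_R$, the fibre $W_x$ is Stein, by Lemma 1, the Corollary to Proposition 1, and (S1). So there is a smooth function $\sigma_x$ on $W$ whose restriction to $W_x$ is strictly psh. As $W\to Z$ is a submersion and $B$ is compact, $\sigma_x$ remains strictly psh along the fibres at all points of $B$ lying over some neighbourhood of $x$.

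We combine finitely many of the $\sigma_x$ by a partition of unity on $Z$, whose members are constant on the fibres. This gives a smooth function on $W$ which is strictly psh along the fibres at every point of $B$. By (H), it becomes strictly psh at the points of $B$ after we add a large multiple of $\psi$. Multiplying by a cut-off function equal to $1$ near $B$, we obtain a smooth function $\sigma$ on $W$, with compact support, which is strictly psh at the points of $B$.

Let $\lambda:\R\to\R$ be smooth and convex, zero on $(-\infty,c]$, with $\lambda'>0$ on $(c,\infty)$. The Levi form of $\lambda\circ\Phi$ is semi-positive at all points of $W_R$. It is positive definite where $\Phi>c$, and in particular on the compact set $W_R\cap\{\Phi\geq c+1\}\cap{\rm supp}\,\sigma$. For small $\varepsilon>0$, the function $\lambda\circ\Phi+\varepsilon\sigma$ is therefore strictly psh at every point of $W_R$, and it is an exhaustion of $W_R$. Then
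$$\lambda\circ\Phi+\varepsilon\sigma-\log(R-\psi)$$
is a smooth strictly psh exhaustion of $\{\psi<R\}$. This open set is Stein by (S1), and Theorem 1 follows. \qed

\section{Proof of the Main Lemma}

As in Ueda's work \cite{Ue}, the convexity comes from the first obstruction to flatness along the boundary, which is here the class of Serre's surface. The point is to correct the standard exhaustion of that surface so that it extends across the modified fibre, without losing control of its Levi form, whatever the size of $\theta$.

\subsubsection*{Coordinates}

Let $\zeta$ be the Weierstrass zeta function of $\Lambda$. Its quasi-periods can be written
$$\zeta(z+\gamma)-\zeta(z)=\alpha\gamma+b\bar\gamma\qquad(\gamma\in\Lambda),$$
where $\alpha\in\C$, and $b=\pi/{\rm area}(\C/\Lambda)>0$ by Legendre's relation. Cover $E$ by small open discs $D_0,\dots,D_q$, each identified with a disc in $\C$. We take $D_0\subset U$ centred at $0$, and require the closures of the other discs to avoid $\Lambda$. Over $D_j$, put
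$$p=u+\zeta(z)-\alpha z,\qquad w=zp,\qquad h=p^2-\theta^2\wp(z).$$
A change of disc replaces $(z,p)$ by $(z+\gamma,p+b\bar\gamma)$, for some $\gamma\in\Lambda$. So $p-b\bar z$ does not depend on $j$.

The functions $(z,\theta,w,h)$ identify the part of $N$ over $D_j$ with the submanifold
\begin{equation}\label{model}
w^2=z^2h+\theta^2z^2\wp(z)
\end{equation}
of $D_j\times\C^*\times\C^2$. This is clear for $j\neq0$. For $j=0$, the functions $z\zeta$, $z/t$ and $z^2\wp$ are even, holomorphic, and equal to $1$ at $0$. So $t^{-2}-\wp$ is holomorphic, and $z\zeta-z/t-\alpha z^2=z^2\beta$ with $\beta$ holomorphic. From $u=(v-1)/t$, we get
$$w=\frac zt\,v+z^2\beta,\qquad h=g+2\,\frac zt\,\beta v+z^2\beta^2+\theta^2(t^{-2}-\wp).$$
This is an invertible affine change of the variables $(v,g)$ with holomorphic coefficients, which proves the assertion.

\subsubsection*{The function $\varphi$}

Over $D_j$, define
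$$\varphi_j=\big(1+|h|^2+b^2|w|^2\big)^{1/2}-2b\,{\rm Re}\,w+\frac{b^2}{2}|z|^2+|\theta|^2 .$$
Choose a smooth partition of unity $(\kappa_j)$ on $E$, with $\kappa_j$ compactly supported in $D_j$. Then $\kappa_0=1$ on an open neighbourhood $V$ of $0$. We set
$$\varphi=\sum_j\kappa_j\varphi_j,\qquad \delta=b^2/4 .$$

Fix a compact set $K\subset\C^*$. Over ${\rm supp}\,\kappa_j\times K$, relation (\ref{model}) gives $|w|=O(1+|h|^{1/2})$. Hence $\varphi_j\geq|h|-O(1+|h|^{1/2})$ is an exhaustion there. This proves (a).

The first term of $\varphi_j$ has a positive definite real Hessian in $(w,h)\in\C^2$, and the second is pluriharmonic. So $\varphi_j-\delta|z|^2$ is strictly psh on $D_j\times\C^*\times\C^2$, hence on the submanifold (\ref{model}). The $\kappa_j$ are constant on the fibres of $N\to E\times T$, so (b) follows. So does (c) over $V$, where $\varphi=\varphi_0$.

\subsubsection*{The estimate away from the modified fibre}

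It remains to prove (c) over the compact set $(E\setminus V)\times K$. There, $(z,\theta,p)$ are local coordinates, tending to infinity means that $|p|\to\infty$, and the holomorphic function $G=\theta^2\wp(z)$ is bounded together with its derivatives. We have
$$1+|h|^2+b^2|w|^2=|p|^4\Big(1+\frac{b^2|z|^2-2\,{\rm Re}(G\bar p/p)}{|p|^2}+\frac{1+|G|^2}{|p|^4}\Big).$$
Taking the square root, and using $|p-b\bar z|^2=|p|^2-2b\,{\rm Re}(zp)+b^2|z|^2$, we find
$$\varphi_j=|p-b\bar z|^2+|\theta|^2-{\rm Re}(G\bar p/p)+O(|p|^{-2}).$$
The error term is $|p|^{-2}$ times a smooth function of $(z,\theta,p/|p|,1/|p|)$, up to $1/|p|=0$. So the same bound holds for its derivatives of order at most $2$.

The first two terms and the function $G$ do not depend on $j$. A change of disc adds a constant to $p$, so it alters $\bar p/p$, and its derivatives, by $O(|p|^{-1})$. Consequently, in any one of the charts,
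$$\varphi=|p-b\bar z|^2+|\theta|^2-{\rm Re}(G\bar p/p)+O(|p|^{-1}),$$
again with derivatives up to order $2$. Since $G$ is holomorphic, every term of the Levi form of ${\rm Re}(G\bar p/p)$ contains a derivative of $\bar p/p$, and is $O(|p|^{-1})$. Finally, ${\rm Re}(zp)$ is pluriharmonic. Thus
$$\Lev(\varphi)=|dp|^2+b^2|dz|^2+|d\theta|^2+O(|p|^{-1}),$$
and $\Lev(\varphi)-\delta|dz|^2$ is positive definite for large $|p|$. This proves (c), and the Main Lemma. Part (A) of the Main Theorem is now established. \qed

\section{Appendix: algebraic properties of the fibres}

We prove Theorem 3, hence Part (B) of the Main Theorem.

\subsection{$X(Z)$ is not affine}

Suppose that it is, and let $x\in Z(\C)$. Then $W_x$ is the base of a $\G_m^2$-torsor with affine total space, so it is affine, of dimension $n+1$. Write $u_i,v_i,g_i$ for the coordinates on its $i$-th factor.

A regular function $f$ on $W_x$ is a polynomial in $u_1,\dots,u_n$ whose coefficients are regular on $E\setminus\{0\}$. Over $U$, it is an $\mathcal O(U)$-linear combination of the products $\prod_i g_i^{a_i}v_i^{\epsilon_i}$, with $a_i\geq0$ and $\epsilon_i\in\{0,1\}$. In the graded lexicographic order, such a product has leading term
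$$t^{\epsilon_1+\dots+\epsilon_n}\prod_i u_i^{2a_i+\epsilon_i},$$
and different products have different leading monomials. So the leading coefficient of $f$ is regular on $U$ as well, and is therefore constant.

It follows that the regular functions of degree at most $d$ in the $u_i$ form a space of dimension at most $\binom{d+n}{n}$. Hence there cannot be $n+1$ algebraically independent regular functions on $W_x$, a contradiction.

\subsection{The extension property}

Let $f:Y\setminus S\to X(Z)$ be a morphism, with $Y$ normal and $S$ of codimension at least $2$. Let $Y'$ be the normalization of the closure in $Y\times E$ of the graph of the induced map to $E$. The projection $\mu:Y'\to Y$ is proper and birational, and is an isomorphism over $Y\setminus S$. Let $\pi:Y'\to E$ be the other projection.

The $M^\times$-component of $f$ is a rational section of $\pi^*M$. Its divisor is supported on $\mu^{-1}(S)$, hence is exceptional for $\mu$. It is also numerically trivial, as $M$ has degree $0$. By the negativity lemma \cite[Lemma 3.39]{KM}, an exceptional Cartier divisor which is numerically trivial on the fibres of a proper birational morphism of normal varieties is zero. So $\pi^*M$ is trivial.

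If a fibre of $\mu$ contained a curve, this curve would map onto $E$, because $Y'\to Y\times E$ is finite. Taking norms, we would find that $M$ has finite order, which is false. So $\mu$ is finite, and is an isomorphism since $Y$ is normal.

Thus $\pi$ is defined on $Y$, and $f$ is a section over $Y\setminus S$ of the affine morphism $X(Z)\times_EY\to Y$. Regular functions on a normal variety extend across closed subsets of codimension at least $2$, and therefore so does $f$. \qed

\end{document}
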